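\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}

\newcommand{\fl}{\textsc{Facility Location}\xspace}
\newcommand{\kfl}{\textsc{$k$-Facility Location}\xspace}
\newcommand{\km}{\textsc{$k$-Median}\xspace}
\newcommand{\eps}{\epsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\E}{\mathbf{E}}

\title{A Near-Linear Time Approximation Scheme for\\ Facility Location on Unit Disk Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider \fl with arbitrary opening costs in the shortest-path metric of a unit disk graph whose edges are weighted by Euclidean length. Friggstad, Rezapour, Salavatipour and Sun gave a quasi-polynomial time approximation scheme for this problem and conjectured that it can be made polynomial.

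We give a randomized $(1+\eps)$-approximation that runs in time $2^{(1/\eps)^{O(1)}}n\log^{O(1)}n$, and a deterministic one that runs in time $2^{(1/\eps)^{O(1)}}n^{O(1)}$. Both can respect a hard bound $k$ on the number of open facilities, so they also apply to \km. The same bounds hold on edge-weighted planar graphs, and the deterministic bound holds on every proper minor-closed class. Under the Exponential Time Hypothesis, a dependence on $\eps$ of the form $2^{(1/\eps)^{\Omega(1)}}$ is necessary.
\end{abstract}

\section{Introduction}

Unit disk graphs (UDGs) are a standard model of wireless networks. For a set $P$ of $n$ points in the plane, the graph $G=\mathrm{UDG}(P)$ joins two points $u,v\in P$ whenever $|uv|\le1$, by an edge of length $|uv|$. Let $d_G$ be its shortest-path metric. This metric is Euclidean at small scales and resembles a planar graph metric at large scales. Neither description is accurate to within $1+\eps$ at all scales, so approximation schemes for those two settings do not carry over directly.

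An instance of \kfl consists of clients $C\subseteq P$, facilities $F\subseteq P$ with opening costs $f_i\ge0$, and an integer $k$. We look for a set $D\subseteq F$ with $|D|\le k$ that minimizes
\[
\cost(D)=\sum_{i\in D}f_i+\sum_{j\in C}d_G(j,D).
\]
The case $k=|F|$ is (uncapacitated) \fl, and the case $f\equiv0$ is \km.

In doubling metrics, both problems have near-linear time approximation schemes \cite{CFS}. In planar and minor-free graphs, local search gives a PTAS with running time $n^{(1/\eps)^{O(1)}}$ for \km and for uniform opening costs \cite{CKM}. For planar graphs, Cohen-Addad, Pilipczuk and Pilipczuk gave a PTAS for arbitrary opening costs with running time $n^{2^{O(\eps^{-2}\log(1/\eps))}}$ \cite{CPP}. They also gave \emph{efficient} schemes, that is, schemes with running time $g(\eps)n^{O(1)}$, for uniform opening costs and for \km with $(1+\eps)k$ facilities \cite{CPPesa}. Recently, Le \cite{Le} embedded planar and minor-free graphs into graphs of treewidth $O(\log n/\eps)$ with expected distortion $1+\eps$. That width is optimal, and it is too large to give an efficient scheme.

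For UDGs, there are efficient schemes for Subset TSP and Steiner Tree \cite{KM}, and coresets for clustering \cite{BFI}. The work closest to ours is that of Friggstad, Rezapour, Salavatipour and Sun \cite{FRSS}. They approximate \fl on UDGs within $1+\eps$ in time $n^{O_\eps(\log n)}$, where the hidden constant is $\eps^{-O(\eps^{-2})}$. They obtain a PTAS when $P$ lies in a box of constant size, and they conjecture that their general scheme can be turned into a PTAS. We know of no later improvement. We prove the following.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an instance of \kfl on a UDG and $\eps\in(0,1)$, runs in time $2^{(1/\eps)^{O(1)}}n\log^{O(1)}n$ and finds a $(1+\eps)$-approximate solution with high probability. There is also a deterministic $(1+\eps)$-approximation with running time $2^{(1/\eps)^{O(1)}}n^{O(1)}$.
\end{theorem}

All $O(1)$ exponents here are absolute constants. The proof also improves the planar results above.

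\begin{theorem}\label{thm:planar}
Theorem~\ref{thm:main} holds for edge-weighted planar graphs. Its deterministic part holds for edge-weighted $K_q$-minor-free graphs, with exponents that depend only on $q$.
\end{theorem}

As far as we know, no efficient scheme was known on planar graphs for \km or for \fl with arbitrary opening costs. Our running time has the best possible form: Proposition~\ref{prop:lower} rules out time $2^{o(1/\sqrt\eps)}n^{O(1)}$. However, our power of $1/\eps$ is large, and we do not determine the optimal one.

The proof does not use the recursive separators of \cite{FRSS}. We first give every point $x$ a penalty $p(x)$ such that a client may pay its penalty instead of being connected, with no loss in the approximation. The function $p$ is $1$-Lipschitz. If we divide edge lengths by $p$, then every connection that is noticeably cheaper than the penalty has bounded length, whatever its original scale. We contract clusters that are small in the rescaled lengths and apply Baker's shifting \cite{Baker} to the resulting planar graph. Each connection is then routed through a \emph{single} portal, so errors do not accumulate and the number of portals per bag does not depend on $n$. Very short connections are paid for directly.

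Several ingredients come from earlier work. The penalties are built from the radii of Mettu and Plaxton \cite{MP}, in a smoothed form similar to that of \cite{BHP}. Penalties of a different kind appear in the bounded-box PTAS of \cite{FRSS}. Closing a few optimal facilities to make room for new ones, and indexing the dynamic program by rounded cost, are ideas used in \cite{CFS}. Our portals are related to the additive low-treewidth embeddings of \cite{FKS,CCLMST}; the latter also contracts small clusters. Planar structures of constant distortion were used to obtain $(1+\eps)$-accurate distances in intersection graphs in \cite{CS,CCTZ}.

\section{Preliminaries}

We work in the real RAM model and call a running time \emph{near-linear} if it is $2^{(1/\eps)^{O(1)}}n\log^{O(1)}n$. We assume that $\eps$ is below a small absolute constant and prove a ratio of $1+O(\eps)$. The graph may be disconnected. We discard components without clients, and we assume that $C\ne\emptyset$, that $k\le n$, and that some solution has finite cost.

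Let $H$ consist of the edges of length at most $1$ in a Delaunay triangulation of $P$. This is a planar subgraph of $G$, studied in \cite{LCW}, and it can be computed in $O(n\log n)$ time. We use three known subroutines, each with near-linear total or preprocessing time.

\begin{itemize}
\item \emph{A sparse spanner} \cite{FK}. One can compute a subgraph of $G$ with $O(n/\eps)$ edges that stretches distances by a factor of at most $1+\eps/8$. Let $G_0$ be its union with $H$, and let $d$ be the metric of $G_0$. Then $d_G\le d\le(1+\eps/8)d_G$. \emph{From now on, $\cost$ and the optimum value $\opt$ refer to $d$.}
\item \emph{A distance oracle} \cite{CS}. Distances in $G$ can be approximated within $1+\eps/8$ in time $(\eps^{-1}\log n)^{O(1)}$ per query. Scaling the answers gives values $\tilde d$ with $d\le\tilde d\le(1+\eps)d$.
\item \emph{Ball sizes} \cite{Cohen}. Let $N(i,r)=|\{j\in C:d(i,j)\le r\}|$. One can build a structure that, with high probability, answers all queries $(i,r)$ with values $N(i,r)/2\le\tilde N(i,r)\le N(i,r)$, in polylogarithmic time each. We condition on this event.
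\end{itemize}

We also need the low-diameter decomposition of Klein, Plotkin and Rao.

\begin{theorem}[\cite{KPR,FT}]\label{thm:kpr}
Let $H$ be a $K_q$-minor-free graph with edge lengths $\ell\ge0$, where $q$ is fixed, and let $\delta>0$. One can sample a set $E'$ of edges such that $\Pr[e\in E']=O(\ell(e)/\delta)$ for every edge $e$, and any two vertices in the same component of $H-E'$ are at $\ell$-distance at most $\delta$ in $H$.
\end{theorem}

The algorithm performs $O(1)$ rounds. Each round runs a shortest-path computation in every current component and cuts the components into annuli, using one random offset. It therefore takes $O(n\log n)$ time and has only $n^{O(1)}$ possible outcomes.

The next lemma combines Baker's technique with bounds on weak colouring numbers. It is derived from the literature in the Appendix.

\begin{lemma}\label{lem:regions}
Let $Q$ be an unweighted planar graph with at most $n$ vertices, and let $h\ge2$ be an integer. In time $2^{O(h)}n\log n$ one can compute the following.
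\begin{enumerate}
\item[(a)] A set $B\subseteq E(Q)$, drawn uniformly from $h$ disjoint candidates, and a tree decomposition of $Q-B$ with width $O(h)$ and $O(n)$ nodes.
\item[(b)] A linear order on $V(Q)$ and, for every vertex $K$, its \emph{region} $R_K$. This is the set of vertices joined to $K$ by a path of at most $h$ edges in $Q-B$ on which $K$ is the smallest vertex. Every vertex lies in at most $h^{O(1)}$ regions.
\end{enumerate}
The same holds for $K_q$-minor-free graphs, with $q$ fixed, in time $2^{O(h)}n^{O(1)}$.
\end{lemma}

Note that $R_K$ is connected in $Q-B$.

\subsection{Starting point: radii and penalties}\label{sec:pen}

We begin with a rough estimate of $\opt$. Let $\tau\ge0$ be the least number such that, in the subgraph of $G_0$ formed by the edges of length at most $\tau$, at most $k$ components contain a client and each of them contains a facility of cost at most $\tau$. We find $\tau$ by binary search over the edge lengths and opening costs. Then $\tau\le\opt\le2n^2\tau$. If $\tau=0$ we have found an optimal solution. Otherwise one of $O(\log n)$ values $U$ satisfies $\opt\le U<2\,\opt$.

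A \emph{guess} consists of one of these values $U$ and a power of two $\sigma$ with $1\le\sigma\le k$. Fix a guess and put
\[
\lambda=2U/\sigma .
\]
Remove from $F$ every facility $i$ with $f_i>U$ or $d(i,C)>U$. If some component is left without a facility, reject the guess. When $U\ge\opt$, every inclusion-minimal optimal solution survives.

For $i\in F$, let $r_i$ be the least number of the form $2^m$, $m\in\mathbb Z$, with $r_i\tilde N(i,r_i)\ge f_i+\lambda$. Then $\lambda/n\le r_i\le12U$, so there are $O(\log n)$ possible radii, and
\begin{equation}\label{eq:radii}
r_i\,N(i,r_i)\ge f_i+\lambda,\qquad r_i\,N(i,r_i/2)<4(f_i+\lambda).
\end{equation}
Define the \emph{penalty} of a point and the \emph{penalized cost} of a set of facilities by
\[
p(x)=\min_{i\in F}\bigl(d(x,i)+3r_i\bigr),\qquad
\Phi(D)=\sum_{i\in D}f_i+\sum_{j\in C}\min\{p(j),d(j,D)\}.
\]
One run of Dijkstra's algorithm computes $p$. It is positive and finite, and $|p(x)-p(y)|\le d(x,y)$.

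\begin{lemma}\label{lem:mass}
Let $i\in F$, $A\subseteq C$ and $c=f_i+\sum_{j\in A}d(j,i)$. Then $|A|\,p(i)\le12(c+\lambda)$ and $\sum_{j\in A}p(j)\le13(c+\lambda)$.
\end{lemma}
\begin{proof}
Split $A$ according to whether $d(j,i)\le r_i/2$. By \eqref{eq:radii},
\[
|A|\,r_i\le4(f_i+\lambda)+2\sum_{j\in A}d(j,i)\le4(c+\lambda).
\]
Now use $p(i)\le3r_i$ and $p(j)\le d(j,i)+3r_i$.
\end{proof}

Penalties can be removed at no cost by opening a few more facilities.

\begin{lemma}\label{lem:repair}
Given $D\subseteq F$ with $\Phi(D)\le2U$, one can find in near-linear expected time a set $D'\supseteq D$ with $\cost(D')\le\Phi(D)$ and $|D'|\le|D|+\sigma-1$.
\end{lemma}
\begin{proof}
Start with $D'=D$ and scan the facilities in order of nondecreasing radius. Add $i$ to $D'$ if $d(i,D')>3r_i$. Once $i$ has been scanned, $d(i,D')\le3r_i$. So at the end $d(j,D')\le p(j)$ for all $j$, and $\cost(D')=\Phi(D')$.

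Consider the moment just before $i$ is added, and a client $j$ with $d(i,j)\le r_i$. We have $d(j,D')>2r_i$. Write $p(j)=d(j,i')+3r_{i'}$. If $r_{i'}\ge r_i$, then $p(j)\ge3r_i$. Otherwise $i'$ has already been scanned, and $p(j)\ge d(j,D')$. In both cases the term of $j$ in $\Phi(D')$ exceeds $2r_i$, and after the addition it is at most $r_i$. By \eqref{eq:radii}, the addition lowers $\Phi(D')$ by more than $r_iN(i,r_i)-f_i\ge\lambda$. Since $\Phi(D)\le\sigma\lambda$, there are fewer than $\sigma$ additions. The running time is analysed in the Appendix.
\end{proof}

\subsection{Following paths of a UDG in a planar subgraph}

The graph $H$ does not preserve distances within $1+\eps$. We use it only to locate portals, and for that we need a walk in $H$ that stays close to a given edge of $G$. For any $a,b\in P$, the Delaunay triangulation contains
\begin{enumerate}
\item[(D1)] an $a$--$b$ path of length at most $2.42\,|ab|$ \cite{KG}, and
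\item[(D2)] an $a$--$b$ path whose vertices lie in the closed disk with diameter $ab$ \cite{DFS}.
\end{enumerate}
Degenerate inputs are triangulated by symbolic perturbation; both properties survive the passage to the limit.

\begin{lemma}\label{lem:shadow}
For every edge $ab$ of $G$ there is an $a$--$b$ walk in $H$ of length $O(\eps^{-2}|ab|)$ on which every vertex $x$ satisfies $d(a,x)\le(1+\eps/2)|ab|$.
\end{lemma}
\begin{proof}
Take the path from (D2). Its edges have length at most $|ab|\le1$, so it lies in $H$, and each of its vertices $x$ has $d_G(a,x)\le|ab|$. Partition the disk with a grid into $O(\eps^{-2})$ parts of diameter at most $\eps|ab|/20$.

Start at $a$ and repeat two steps until $b$ is reached. First use (D1) to go from the current vertex to the last vertex of the path in the same part. This detour has length at most $\eps|ab|/8<1$, so it lies in $H$. Then follow the next edge of the path. Each part is used at most once, which gives the length bound. Every vertex $x$ of the walk has $d_G(a,x)\le(1+\eps/8)|ab|$, and $(1+\eps/8)^2\le1+\eps/2$.
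\end{proof}

We call this walk the \emph{shadow} of $ab$. Shadows are used only in the analysis.

\section{Proof of Theorem \ref{thm:main}}

Lemma~\ref{lem:repair} opens extra facilities, so we need a near-optimal solution that leaves room for them.

\begin{lemma}\label{lem:slack}
There are an integer $s\ge0$ and a subset $D^\circ$ of an inclusion-minimal optimal solution such that $|D^\circ|\le k-s$, $\cost(D^\circ)\le(1+\eps)\opt$, and
\[
\cost(D^\circ-i)-\cost(D^\circ)>\frac{\eps\cdot\opt}{s+1}\qquad\text{for all }i\in D^\circ .
\]
\end{lemma}
\begin{proof}
For a set $D$ of finite cost and $i\in D$, closing $i$ increases the cost by
\[
-f_i+\sum_{j\in C:\ d(j,i)<\infty}\max\{0,\ d(j,D-i)-d(j,i)\}.
\]
This quantity can only grow when $D$ shrinks. Start with an inclusion-minimal optimal solution and repeatedly close the facility that gives the smallest increase. The increases satisfy $\Delta_1\le\Delta_2\le\cdots$, and eventually one is infinite. Let $s$ be the largest integer with $\Delta_1+\dots+\Delta_s\le\eps\cdot\opt$, and let $D^\circ$ be the set left after $s$ steps. Then $(s+1)\Delta_{s+1}\ge\Delta_1+\dots+\Delta_{s+1}>\eps\cdot\opt$.
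\end{proof}

Call the guess $(U,\sigma)$ \emph{correct} if $\opt\le U<2\,\opt$ and $\sigma\le s+1<2\sigma$. One of the $O(\log^2n)$ guesses is correct. Most of this section is devoted to the following lemma.

\begin{lemma}\label{lem:main}
There is a near-linear time algorithm that, for a correct guess, finds with probability at least $1/2$ a set $D\subseteq F$ with $|D|\le k-\sigma+1$ and $\Phi(D)\le(1+O(\eps))\opt$.
\end{lemma}

The randomized part of Theorem~\ref{thm:main} follows. For a successful run we have $\Phi(D)\le2U$, so Lemma~\ref{lem:repair} gives a set $D'$ with $|D'|\le k$ and $\cost(D')\le(1+O(\eps))\opt$. We run the algorithm $O(\log n)$ times for every guess, abort runs that exceed a large constant times their expected time bound, and return the cheapest set found that has at most $k$ facilities. Derandomization is treated at the end of Section~\ref{sec:dp}.

From now on the guess is correct. Then $|D^\circ|\le k-\sigma+1$, and closing any facility of $D^\circ$ increases the cost by more than $\eps(U/2)/(2\sigma)=\eps\lambda/8$. Assign every client $j$ to a nearest facility $i(j)\in D^\circ$. Let $A_i$ be the set of clients assigned to $i$, and let $c_i=f_i+\sum_{j\in A_i}d(j,i)$. Call $i\in D^\circ$ \emph{heavy} if $c_i\ge\lambda$ and \emph{light} otherwise. Put
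\[
\gamma=\eps/600 .
\]
The next lemma says that the clients of heavy facilities can afford an error of $\gamma p(j)$, and that the clients of light facilities have no second facility that close.

\begin{lemma}\label{lem:light}
\begin{enumerate}
\item[(a)] $\sum_{j:\ i(j)\text{ is heavy}}p(j)\le26\,\cost(D^\circ)$.
\item[(b)] If $i(j)$ is light, $i'\in D^\circ$ and $d(j,i')\le\gamma p(j)$, then $i'=i(j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For heavy $i$, Lemma~\ref{lem:mass} gives $\sum_{j\in A_i}p(j)\le26c_i$. This proves (a).

For (b), let $i=i(j)$ and suppose $i'\ne i$. Since $d(j,i)\le d(j,i')\le\gamma p(j)$, we have $p(i)\ge(1-\gamma)p(j)$ and $d(i,i')\le2\gamma p(j)\le3\gamma p(i)$. By Lemma~\ref{lem:mass}, $|A_i|\,p(i)\le24\lambda$. Closing $i$ and sending $A_i$ to $i'$ therefore increases the cost by at most $|A_i|\,d(i,i')\le72\gamma\lambda<\eps\lambda/8$, a contradiction.
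\end{proof}

\subsection{Decomposition into Cells and Portals}\label{sec:portals}

In this subsection we use only that $p$ is positive and $1$-Lipschitz.

\begin{definition}\label{def:portal}
A \emph{portal system of width $w$} consists of a partition $\mathcal X$ of $P$ into \emph{cells}, a set $Z$ of \emph{portals}, a set $Z(v)\subseteq Z$ for each $v\in P$, and a number $\alpha(v,z)\ge0$ for each $z\in Z(v)$. Write $X(v)$ for the cell of $v$, and put
\[
\hat d(u,v)=\min_{z\in Z(u)\cap Z(v)}\bigl(\alpha(u,z)+\alpha(v,z)\bigr),
\]
where $\min\emptyset=\infty$. We require the following.
\begin{enumerate}
\item[(i)] $\hat d(u,v)\ge d(u,v)$ for all $u,v$, and $d(u,v)\le\gamma p(u)$ whenever $X(u)=X(v)$.
\item[(ii)] For each portal $z$, the numbers $\alpha(v,z)$ take at most $w$ distinct values.
\item[(iii)] The system comes with a tree decomposition of width at most $w$, with $O(n)$ nodes, of the graph on $P\sqcup\mathcal X\sqcup Z$ obtained by making each set $\{v,X(v)\}\cup Z(v)$ a clique.
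\end{enumerate}
Define $\loss(u,v)=0$ if $X(u)=X(v)$. Otherwise define
\[
\loss(u,v)=\max\bigl\{0,\ \min\{p(u),\hat d(u,v)\}-d(u,v)\bigr\}.
\]
\end{definition}

\begin{lemma}\label{lem:portal}
One can sample in near-linear time a portal system of width $(1/\eps)^{O(1)}$ such that $\E[\loss(u,v)]=O(\eps)\,d(u,v)$ for all $u,v\in P$.
\end{lemma}

Put $\theta=\eps^5$ and $h=\lceil\eps^{-9}\rceil$. Give each edge $ab$ of $H$ the rescaled length
\[
\ell(ab)=\frac{|ab|}{\min\{p(a),p(b)\}} .
\]

\begin{claim}\label{cl:scale}
If $u$ and $v$ are at $\ell$-distance at most $\delta\le1/2$ in $H$, then $d(u,v)\le2\delta p(u)$.
\end{claim}
\begin{proof}
Follow a shortest path from $u$. A step from $a$ to $b$ has $d(a,b)=|ab|\le\ell(ab)p(a)$, and so $p(b)\le(1+\ell(ab))p(a)$. Thus $p\le e^\delta p(u)\le2p(u)$ on the whole path. Now sum the bounds on $|ab|$.
\end{proof}

\paragraph{Clusters.}
Apply Theorem~\ref{thm:kpr} to $(H,\ell)$ twice, obtaining $E_1$ for $\delta=\gamma/2$ and $E_2$ for $\delta=\theta/2$. The components of $H-(E_1\cup E_2)$ are the \emph{clusters}. By Claim~\ref{cl:scale}, any two points $x,y$ of a cluster satisfy $d(x,y)\le\theta p(x)$. In each cluster $K$ choose a point $o_K$, and put $p_K=p(o_K)$. Contracting the clusters of $H$ gives a simple unweighted planar graph $Q$. Apply Lemma~\ref{lem:regions} to $Q$ and $h$, with fresh randomness, to obtain $B$ and the regions $R_K$.

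\paragraph{Cells.}
Delete from $H$ the edges of $E_1$ and all edges whose image in $Q$ belongs to $B$. The remaining components are the cells. Each cell is a union of clusters, and these clusters form a connected set in $Q-B$. Each cell also lies in one component of $H-E_1$, so Claim~\ref{cl:scale} gives the second half of (i).

\paragraph{Portals.}
For each cluster $K$ we choose a set $Y_K\subseteq P$.
\begin{itemize}
\item If $p_K\ge1/\theta$, let $Y_K=\{o_K\}$.
\item If $p_K<1/\theta$, cover the Euclidean disk of radius $5p_K/\eps$ around $o_K$ by $O(\eps^{-2}\theta^{-2})$ squares of side $\theta p_K/2$. Let $Y_K$ contain one point of $P$ from every square that has one. These points are found with a range tree.
\end{itemize}
The portals are the pairs $z=(K,y)$ with $y\in Y_K$. For such a portal and each point $v$ whose cluster lies in $R_K$, let $\alpha(v,z)$ be $\tilde d(v,y)$ rounded up to a multiple of $\theta p_K$. Put $z$ in $Z(v)$ if $\alpha(v,z)\le5p_K/\eps$. The triangle inequality gives the first half of (i), and (ii) holds with $O(\eps^{-1}\theta^{-1})$ values.

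\paragraph{The tree decomposition.}
Start with the tree decomposition of $Q-B$. Replace each bag by the set of all cells that contain one of its clusters, together with all portals $(K,y)$ such that $R_K$ contains one of its clusters. Cells and regions are connected in $Q-B$, so the nodes that contain a given cell or portal form a subtree. For each point $v$, attach a leaf with bag $\{v,X(v)\}\cup Z(v)$ to a node whose old bag contained the cluster of $v$. This gives (iii) with width $O(h)\cdot h^{O(1)}\cdot O(\eps^{-2}\theta^{-2})=(1/\eps)^{O(1)}$.

The construction makes $(1/\eps)^{O(1)}n$ oracle and range queries, so it takes near-linear time. It remains to bound the loss.

\begin{proof}[Proof of Lemma~\ref{lem:portal}]
Fix $u\ne v$ and put $L=d(u,v)$. If $L>(1-\eps)p(u)$, then $\loss(u,v)\le\eps p(u)\le2\eps L$. So assume $L\le(1-\eps)p(u)$.

Let $\Pi$ be a shortest $u$--$v$ path in $G_0$. Let $W$ be the walk in $H$ obtained by replacing each edge of $\Pi$, directed from $u$ to $v$, by its shadow. By Lemma~\ref{lem:shadow}, every vertex $x$ of $W$ satisfies $d(u,x)\le(1+\eps/2)L\le(1-\eps/2)p(u)$. Hence
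\begin{equation}\label{eq:pW}
\eps p(u)/2\le p(x)\le2p(u).
\end{equation}
The length of $W$ is $O(\eps^{-2}L)$, so its $\ell$-length is $O(\eps^{-3}L/p(u))$.

Let $\mathcal S$ be the event that $W$ uses an edge of $E_1$. Let $\nu$ be the number of steps of $W$ along edges of $E_1\cup E_2$, counted with multiplicity. Theorem~\ref{thm:kpr} gives
\[
\Pr[\mathcal S]=O\bigl(\eps^{-4}L/p(u)\bigr),\qquad \E[\nu]=O\bigl(\eps^{-8}L/p(u)\bigr).
\]
The image of $W$ in $Q$ is a walk with at most $\nu$ edges. Let $\mathcal B$ be the event that $\nu>h$ or that this image uses an edge of $B$. Given $E_1$ and $E_2$, each edge of $Q$ lies in $B$ with probability at most $1/h$. By Markov's inequality and the union bound,
\[
\Pr[\mathcal B]\le2\,\E[\nu]/h=O\bigl(\eps L/p(u)\bigr).
\]

Suppose that $\mathcal B$ does not occur. Let $K$ be the smallest cluster that $W$ visits, in the order of Lemma~\ref{lem:regions}, and let $x$ be a vertex of $W$ in $K$. The clusters of $u$ and $v$ both lie in $R_K$. Since $d(x,o_K)\le\theta p(x)$, inequality \eqref{eq:pW} gives
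\[
\eps p(u)/4\le p_K\le3p(u).
\]
We claim that some $y\in Y_K$ is within distance $3\theta p_K$ of a vertex of $\Pi$.
\begin{itemize}
\item Suppose $p_K\ge1/\theta$. The vertex $x$ lies on the shadow of some edge $ab$ of $\Pi$, so $d(a,x)\le2\le2\theta p_K$. Thus $d(a,o_K)\le3\theta p_K$.
\item Suppose $p_K<1/\theta$. Then $|uo_K|\le d(u,x)+d(x,o_K)\le p(u)+\theta p_K\le5p_K/\eps$, so $u$ lies in one of the squares. The point $y$ chosen from that square has $|uy|\le\theta p_K/\sqrt2<1$. Hence $d_G(u,y)=|uy|$ and $d(u,y)\le\theta p_K$.
\end{itemize}
For this $y$ we have $d(u,y)+d(v,y)\le L+6\theta p_K$. So the portal $z=(K,y)$ satisfies
\[
\alpha(u,z)+\alpha(v,z)\le(1+\eps)(L+6\theta p_K)+2\theta p_K\le(1+\eps)L+14\theta p_K .
\]
Since $(1+\eps)L\le p(u)\le4p_K/\eps$, the right side is at most $5p_K/\eps$. Therefore $z\in Z(u)\cap Z(v)$, and $\hat d(u,v)\le(1+\eps)L+42\theta p(u)$.

If neither $\mathcal B$ nor $\mathcal S$ occurs, then $W$ lies in one cell and the loss is zero. The loss never exceeds $p(u)$. Altogether,
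\[
\E[\loss(u,v)]\le\Pr[\mathcal B]\,p(u)+\eps L+42\theta p(u)\Pr[\mathcal S]=O(\eps L).\qedhere
\]
\end{proof}

\subsection{Dynamic Program}\label{sec:dp}

Sample a portal system by Lemma~\ref{lem:portal}, and let $w$ be its width. Connections inside a cell will not use portals. Instead, one facility will pay for the whole cell. For $i\in F$, let $S_i=\sum_{j\in C\cap X(i)}d(i,j)$. The next lemma uses the sampling method of \cite{CCK} and is proved in the Appendix.

\begin{lemma}\label{lem:sums}
In near-linear time one can compute numbers $\tilde S_i$ such that, with high probability, $S_i\le\tilde S_i\le(1+6\eps)S_i$ for all $i\in F$.
\end{lemma}

Assume that these bounds hold. A \emph{marked solution} is a pair $(D,M)$ with $M\subseteq D\subseteq F$ and $|D|\le k-\sigma+1$. A cell is \emph{active} if it contains a facility of $M$. Define
\[
\Psi(D,M)=\sum_{i\in D}f_i+\sum_{i\in M}\tilde S_i+\sum_{j\in C:\ X(j)\text{ inactive}}\min\{p(j),\hat d(j,D)\}.
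\]
Since $\tilde S_i\ge S_i$ and $\hat d\ge d$, we have $\Phi(D)\le\Psi(D,M)$. Let $\Psi^*$ be the minimum of $\Psi$ over all marked solutions.

\begin{lemma}\label{lem:compare}
$\Psi^*\le(1+7\eps)\cost(D^\circ)+\sum_{j\in C}\loss(j,i(j))$.
\end{lemma}
\begin{proof}
Let $M$ contain one facility of $D^\circ$ from every cell that meets $D^\circ$. We bound $\Psi(D^\circ,M)$ client by client.

If $X(j)$ is inactive, then $X(j)\ne X(i(j))$, and $j$ contributes at most $d(j,i(j))+\loss(j,i(j))$.

Otherwise let $i'$ be the marked facility in $X(j)$, and charge $(1+6\eps)d(j,i')$ to $j$. These charges cover $\sum_{i\in M}\tilde S_i$. By (i), $d(j,i')\le\gamma p(j)$. If $i(j)$ is light, then $i'=i(j)$ by Lemma~\ref{lem:light}(b), and the charge is $(1+6\eps)d(j,i(j))$. If $i(j)$ is heavy, the charge is at most $4\gamma p(j)$. By Lemma~\ref{lem:light}(a), the charges of this last kind add up to at most $104\gamma\,\cost(D^\circ)\le\eps\,\cost(D^\circ)$.
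\end{proof}

\begin{lemma}\label{lem:dp}
If $(1+2\eps)(\Psi^*+\eps U)\le2U$, then one can find in near-linear time a marked solution with $\Psi(D,M)\le(1+2\eps)(\Psi^*+\eps U)$.
\end{lemma}
\begin{proof}
\textbf{Variables.} Each portal $z$ has a variable $t_z$, which is $\infty$ or one of the at most $w$ values $\alpha(\cdot,z)$. Each cell $X$ has a bit $b_X$. Each facility is closed, open, or open and marked. The variable $t_z$ is \emph{supported} if $t_z=\infty$ or some open facility $i$ has $z\in Z(i)$ and $\alpha(i,z)\le t_z$. The bit $b_X$ is \emph{supported} if $b_X=0$ or $X$ contains a marked facility.

An open facility pays $f_i$, plus $\tilde S_i$ if it is marked. A client $j$ pays nothing if $b_{X(j)}=1$, and otherwise it pays
\[
\min\Bigl\{p(j),\ \min_{z\in Z(j)}\bigl(\alpha(j,z)+t_z\bigr)\Bigr\}.
\]
If all variables are supported, the total payment is at least $\Psi(D,M)$ for the sets $D$ and $M$ of open and marked facilities. Equality holds when each $t_z$ has its least supported value and each $b_X$ has its greatest. So it suffices to minimize the total payment over supported assignments with at most $k-\sigma+1$ open facilities. Round the payment of each point up to a multiple of $\eps U/n$. This adds at most $\eps U$ to the total.

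\textbf{States.} By \cite{BH}, the tree decomposition can be converted in near-linear time into a rooted binary one with $O(n)$ nodes, width at most $3w+2$, and $\Lambda=O(\log n)$ levels. Assign each point $v$ to one node whose bag contains the clique $\{v,X(v)\}\cup Z(v)$. Each node receives at most $3w+3$ points.

A \emph{partial solution} at a node gives values to all variables that occur in its subtree, and a status to all facilities assigned in its subtree. Those of its variables that are not in the node's bag must be supported by these facilities. This loses nothing, because every point that involves such a variable is assigned in the subtree. The \emph{cost} of a partial solution is the rounded payment of the points assigned in the subtree. Its \emph{state} consists of the values of the variables in the bag and the set of those that are already supported. There are $w^{O(w)}$ states.

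\textbf{Filling the table.} Put $\eta=\eps/\Lambda$ and discard partial solutions of cost more than $2U$. Divide the remaining costs into classes: the value $0$, and the intervals between consecutive numbers $(1+\eta)^m\eps U/n$ for $m\ge0$. There are $(\eps^{-1}\log n)^{O(1)}$ classes. For each node, state and class, we store one partial solution with the fewest open facilities among those generated, represented by pointers to the entries it was built from.

To generate partial solutions at a node, try all values of the variables in its bag, all statuses of the facilities assigned to it, and one stored entry from each child. Accept a combination if the values agree on shared variables and every variable that is in a child's bag but not in the node's bag is supported. Costs and numbers of open facilities add. The total time is $n\,w^{O(w)}(\eps^{-1}\log n)^{O(1)}$.

\textbf{Correctness.} Fix an optimal supported assignment; its rounded cost is at most $\Psi^*+\eps U$. Consider a node whose subtree has $m$ levels, and let $c$ be the cost of the restriction of the assignment to that subtree. We claim that some stored entry has the same state as the restriction, no more open facilities, and cost at most $(1+\eta)^mc$.

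By induction, the children have such entries. Combine them with the choices that the fixed assignment makes at the node. The result has the required state, no more open facilities, and cost at most $(1+\eta)^{m-1}c$. It is not discarded, because $(1+\eta)^\Lambda\le1+2\eps$. Replacing it by the stored entry of its class loses a factor of at most $1+\eta$ and does not increase the number of open facilities. This proves the claim.

At the root, return the cheapest entry in which all variables are supported and at most $k-\sigma+1$ facilities are open.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The set $D^\circ$ and the assignment $i(\cdot)$ do not depend on the portal system. By Lemma~\ref{lem:portal}, $\E\bigl[\sum_j\loss(j,i(j))\bigr]=O(\eps)\opt$. By Markov's inequality, this sum is $O(\eps)\opt$ with probability at least $3/4$. If it is, and the bounds of Lemma~\ref{lem:sums} hold, then Lemma~\ref{lem:compare} gives $\Psi^*\le(1+O(\eps))\opt$. Since $\opt\le U<2\,\opt$ and $\eps$ is small, Lemma~\ref{lem:dp} applies. It returns $(D,M)$ with $\Phi(D)\le\Psi(D,M)\le(1+O(\eps))\opt$.
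\end{proof}

\paragraph{Derandomization.}
In polynomial time we can compute $d$, $N$ and $S_i$ exactly, and carry out the scan of Lemma~\ref{lem:repair} with arbitrary tie-breaking. The only remaining random objects are $E_1$, $E_2$ and $B$. They have $h\cdot n^{O(1)}$ joint outcomes, and we try them all. For at least one outcome, $\sum_j\loss(j,i(j))$ is at most its expectation. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Other Graph Classes and a Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Take $G_0=H=G$, and read $|ab|$ as the length of the edge $ab$. Let each edge be its own shadow, and let $Y_K=\{o_K\}$ for every cluster. In the proof of Lemma~\ref{lem:portal} we now have $W=\Pi$. So the vertex $x$ lies on $\Pi$, and $o_K$ is within distance $\theta p_K$ of it. No other step uses the geometry.

For planar graphs, the values $\tilde d$ come from Thorup's $(1+\eps)$-approximate distance oracle \cite{Thorup}, which has near-linear preprocessing time and query time $(\eps^{-1}\log n)^{O(1)}$. For $K_q$-minor-free graphs we use exact distances. The graph $Q$ is then $K_q$-minor-free as well, so Theorem~\ref{thm:kpr} and Lemma~\ref{lem:regions} apply.
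\end{proof}

\begin{proposition}\label{prop:lower}
Unless the Exponential Time Hypothesis (ETH) fails, \fl has no $(1+\eps)$-approximation with running time $2^{o(1/\sqrt\eps)}n^{O(1)}$, even on UDGs that are planar and have uniform opening costs. The same holds for randomized algorithms under randomized ETH.
\end{proposition}
\begin{proof}
Under ETH, a minimum dominating set of $\mathrm{UDG}(P)$ for $P\subseteq\mathbb Z^2$ cannot be found in time $2^{o(\sqrt n)}$ \cite{dBBKMZ}. Given such a $P$, put $C=F=P$ and $f_i=2$. All edges have length $1$, so a dominating set $D$ costs $n+|D|$. Any solution can be made dominating at no extra cost by opening the undominated points, since each of them was paying at least $2$. Finite costs are integers and the optimum is at most $2n$. So a scheme run with $\eps=1/(2n+1)$ yields a minimum dominating set.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:regions}]
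Given a linear order on the vertices of a graph, say that $x$ \emph{weakly reaches} $y$ if some $x$--$y$ path with at most $h$ edges has $y$ as its smallest vertex. For (b) it suffices to find an order of $Q$ in which every vertex weakly reaches at most $h^{O(1)}$ vertices. The regions are then computed by processing the vertices in increasing order: run a breadth-first search of depth $h$ from $K$ in what remains of $Q-B$, then delete $K$. This search scans only edges inside $R_K$, of which there are $O(|R_K|)$.

Let $Q$ be planar. By \cite{DJMMUW}, $Q$ is a subgraph of the strong product of a path and a graph $T$ of treewidth at most $8$. This representation and a tree decomposition of $T$ can be found in $O(n\log n)$ time \cite{Morin}. Thus each vertex of $Q$ is identified by a vertex of $T$ and an integer row. Adjacent vertices have equal or adjacent coordinates in $T$, and their rows differ by at most one.

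Choose a random residue modulo $h$. Let $B$ contain the edges between rows $m$ and $m+1$ for all $m$ with that residue. Each component of $Q-B$ occupies at most $h$ rows, so it has treewidth less than $9h$. A decomposition of width $O(h)$ is found in time $2^{O(h)}n$ \cite{BDDFLP}.

By \cite{GKRSS}, the tree decomposition of $T$ yields an order in which every vertex of $T$ weakly reaches at most $\binom{h+8}{8}$ vertices. Order $V(Q)$ by the coordinate in $T$, breaking ties arbitrarily. If $x$ weakly reaches $y$ in $Q$, then the same holds for their coordinates in $T$, and their rows differ by at most $h$. So $x$ weakly reaches at most $(2h+1)\binom{h+8}{8}$ vertices.

Now let $Q$ be $K_q$-minor-free. By \cite{DHK}, its edges can be partitioned in polynomial time into $h$ classes such that deleting any one class leaves treewidth $O(h)$. Let $B$ be a random class and apply \cite{BDDFLP} again. The greedy shortest-path construction of \cite{HOQRS} gives, in polynomial time, an order in which every vertex weakly reaches $O(h^{q-1})$ vertices.
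\end{proof}

\begin{proof}[Running time in Lemma~\ref{lem:repair}]
We follow the net construction of \cite{EHS}. Maintain the labels $d(v,D')$ for all $v\in P$. When a facility is added, run Dijkstra's algorithm from it in $G_0$, continuing only through vertices whose label decreases. Scan facilities of equal radius in uniformly random order.

Fix a radius $r$ and a vertex $v$. Call a facility $i$ of radius $r$ \emph{eligible} if $d(i,D')>3r$, and let $I_v$ be the set of eligible facilities with $d(v,i)<d(v,D')$. This set only shrinks. The next facility added is uniform among the eligible ones, and the label of $v$ decreases exactly when that facility belongs to $I_v$. Conditioned on this, it is uniform in $I_v$, so $|I_v|$ is at least halved with probability at least $1/2$. Thus the label of $v$ decreases $O(\log n)$ times in expectation for each of the $O(\log n)$ radii. Each decrease costs $O(\deg_{G_0}(v)\log n)$ time.
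\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sums}]
Fix a cell $X$ and let $A=C\cap X$. If $A=\emptyset$, put $\tilde S_i=0$. Otherwise write $S(x)=\sum_{j\in A}d(x,j)$ for $x\in X$. By the triangle inequality, a uniformly random $x\in A$ has $\E[S(x)]\le2\min_{y\in X}S(y)$. Draw $O(\log n)$ such points, and keep the point $x$ that minimizes $T=\sum_{j\in A}\tilde d(x,j)$. With high probability, $S(x)\le T\le8S_i$ for all facilities $i\in X$. In that case $|A|\,d(i,x)\le S_i+S(x)\le9S_i$.

Sample a client $j\in A$ with probability
\[
\pi_j=\frac1{2|A|}+\frac{\tilde d(x,j)}{2T},
\]
or uniformly if $T=0$. The random variable $\tilde d(i,j)/\pi_j$ has its mean in $[S_i,(1+\eps)S_i]$. It is nonnegative and at most
\[
\frac{2\bigl(d(i,x)+d(x,j)\bigr)}{\pi_j}\le4|A|\,d(i,x)+4T\le68S_i .
\]
By Hoeffding's inequality, the average of $O(\eps^{-2}\log n)$ independent samples is within $\eps S_i$ of the mean with high probability. Let $\tilde S_i$ be this average divided by $1-\eps$, and take a union bound over all facilities. The cell $X$ uses $O(\eps^{-2}|X|\log n)$ oracle queries.
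\end{proof}

\end{document}
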